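\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\pH}{{}^{p}\mathcal{H}}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{Supp}

\title{The decomposition theorem near a K\"ahler fibre}
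\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f: X \to Y$ be a proper holomorphic map such that one fibre, with arbitrary singularities, is a K\"ahler space. We prove that the decomposition theorem, the relative hard Lefschetz theorem and the injectivity and torsion-freeness theorems of birational geometry hold near this fibre.
\end{abstract}

\maketitle

\section{Introduction}

The bimeromorphic geometry of compact K\"ahler spaces is by now close to that of projective varieties. Minimal models were constructed by H\"oring and Peternell in dimension three \cite{HP16}, and recently in every dimension \cite{HX26, HW26}. For families there remains a basic difficulty. The Hodge-theoretic results on a morphism $f: X \to Y$ require that $f$ is a K\"ahler morphism, so that one cohomology class is K\"ahler on all nearby fibres. A deformation of a K\"ahler space, or even of a projective variety, need not have this property. In the Kuranishi family of a K3 surface no non-zero class stays of type $(1,1)$, and the variation of Hodge structure on $H^2$ has no real polarisation.

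If $f$ is smooth, the stability theorem of Kodaira and Spencer \cite{KS60} shows that the nearby fibres are K\"ahler, and one can argue fibre by fibre. For singular fibres stability fails \cite{Moi75}. We show that a hypothesis on one fibre is nevertheless enough:

\begin{theorem} \label{main}
Let $f: X \to Y$ be a proper holomorphic map between reduced complex spaces. Let $y \in Y$ be a point such that the reduced fibre $X_y$ is a K\"ahler space, and let $\eta \in H^2(X_y, \R)$ be a K\"ahler class. After replacing $Y$ by a neighbourhood of $y$, the class $\eta$ extends to $X$ and the following holds.
\begin{enumerate}[a)]
\item For every $i \geq 0$ the cup product gives an isomorphism of perverse sheaves
$$
\eta^i : \pH^{-i}(Rf_* \IC_X) \longrightarrow \pH^{i}(Rf_* \IC_X).
$$
\item There are subvarieties $Z_\alpha \subset Y$, real local systems $L_\alpha$ on dense Zariski open subsets of $Z_\alpha$ and integers $d_\alpha$ such that
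$$
Rf_* \IC_X \simeq \bigoplus_\alpha \IC_{Z_\alpha}(L_\alpha)[d_\alpha].
$$
\end{enumerate}
\end{theorem}

There is no assumption on the singularities or on $\dim Y$, and $f$ need not be flat. The intersection complex $\IC_X$ can be replaced by any polarisable pure Hodge module, and it suffices that $\eta$ is a K\"ahler class on each irreducible component of $X_y$ (cf. Theorem \ref{general}). In particular the theorem applies to every deformation of a projective variety.

The decomposition theorem is due to Beilinson, Bernstein, Deligne and Gabber for algebraic maps \cite{BBD82}, and to Saito for projective analytic maps \cite{Sai88}. For K\"ahler morphisms it was proved by Saito for constant coefficients \cite{Sai90b} and by Mochizuki for Hodge and twistor modules on K\"ahler manifolds \cite{Moc22}. Arguments that use positivity only on the central fibre are known for normal crossing degenerations: over a disc they go back to \cite{Ste76, GN90}, and Fujisawa treats projective semistable fibres with several parameters \cite{Fuj20}.

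Already the case where $Y$ is a point needs a proof, since a singular K\"ahler space does not come with an embedding in a K\"ahler manifold.

\begin{theorem} \label{absolute}
Let $Z$ be an irreducible compact K\"ahler space of dimension $d$, and let $\eta$ be a K\"ahler class. Then
$$
\eta^i: \IH^{d-i}(Z, \R) \longrightarrow \IH^{d+i}(Z, \R)
$$
is an isomorphism for every $i \geq 0$, and the Hodge--Riemann relations hold on the primitive part.
\end{theorem}

If $(Z, \eta)$ is embedded in a K\"ahler manifold, this is contained in \cite{Moc22}. We degenerate $Z$ to a normal cone and reduce to the theorem of Cattani--Kaplan--Schmid and Kashiwara--Kawai on manifolds.

Let us explain the proof of Theorem \ref{main}. Saito's proof in the projective case takes nearby cycles along a function on $Y$ and uses, by induction, that the direct images over a hypersurface are polarised Hodge modules. In our situation this induction hypothesis is false. Instead we take nearby and vanishing cycles along all the coordinates of $Y$ before using any positivity. This gives an exact functor which detects whether a perverse sheaf vanishes near $y$. On $X$ it produces a mixed Hodge module supported on $X_y$, and we show that a single combination of the monodromy operators polarises it. Theorem \ref{absolute}, with coefficients, now gives statement a). For statement b) we have to isolate one of the monodromy operators again, which we do with the theory of nilpotent orbits.

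As a consequence the local invariant cycle theorem holds over a base of any dimension, and the hard Lefschetz theorem persists on all nearby fibres, K\"ahler or not.

\begin{corollary} \label{cycles}
In the situation of Theorem \ref{main}, suppose that $X$ and $Y$ are connected manifolds and $f$ is surjective. Let $Y^\circ$ be the set of regular values, $B$ a small ball around $y$ and $y' \in B \cap Y^\circ$. Then the specialisation map
$$
H^k(X_y, \R) \longrightarrow H^k(X_{y'}, \R)^{\pi_1(B \cap Y^\circ, y')}
$$
is surjective for every $k$.
\end{corollary}

\begin{corollary} \label{nearby}
In the situation of Theorem \ref{main}, let $V$ be an irreducible component of a fibre sufficiently close to $X_y$, and set $d = \dim V$. Then $\eta^i: \IH^{d-i}(V, \R) \to \IH^{d+i}(V, \R)$ is an isomorphism for every $i \geq 0$.
\end{corollary}

The statements on coherent cohomology need even less: it is sufficient that the fibre is in Fujiki's class $\sC$, i.e. its components are bimeromorphic to K\"ahler manifolds.

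\begin{theorem} \label{injectivity}
Let $f: X \to Y$ be a proper holomorphic map from a complex manifold, and let $y \in Y$ be a point such that $X_y$ is in class $\sC$. Let $\Delta$ be a $\Q$-divisor with simple normal crossing support and coefficients in $(0,1]$, and let $L$ be a line bundle such that $L \sim_\Q K_X + \Delta$. Then for every effective divisor $D$ with $\supp D \subset \supp \Delta$ the natural maps
$$
R^i f_* L \longrightarrow R^i f_* L(D)
$$
are injective near $y$.
\end{theorem}

\begin{corollary} \label{torsionfree}
Let $f: X \to Y$ be a proper surjective holomorphic map between irreducible reduced complex spaces such that $X_y$ is in class $\sC$. Suppose that $(X, \Delta)$ is klt and $L \sim_\Q K_X + \Delta$ is a line bundle. Then near $y$ the sheaves $R^i f_* L$ are torsion-free, and they vanish for $i > \dim X - \dim Y$.
\end{corollary}

These are the theorems of Koll\'ar \cite{Kol86}, Esnault--Viehweg \cite{EV92} and Ambro \cite{Amb14} in the algebraic case. For K\"ahler morphisms torsion-freeness goes back to \cite{Sai90b, Tak95}.

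We end the introduction with the limits of these results. Theorem \ref{main} is false for fibres in class $\sC$, and Corollary \ref{torsionfree} is false for arbitrary compact fibres (cf. Remarks \ref{hopf} and \ref{nakamura}). We do not prove that the direct images are Hodge modules at the points other than $y$. We also do not run a minimal model program in these families: the paper provides only the Hodge-theoretic statements.

\section{Basic Notions}

Complex spaces are reduced. Cohomology groups and perverse sheaves are taken with real coefficients. If $Z$ is reducible, $\IC_Z$ denotes the direct sum of the intersection complexes of its components.

A K\"ahler class on a compact space $Z$ is the class in $H^2(Z, \R)$ of a K\"ahler form with smooth local potentials. Its restriction to a subvariety is a K\"ahler class. If $p: Z' \to Z$ is projective and $\ell$ is the first Chern class of a $p$-ample line bundle, then $p^* \eta + \varepsilon \ell$ is a K\"ahler class for $0 < \varepsilon \ll 1$ \cite[II.1.3.1]{Var89}.

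\subsection{Lefschetz structures}

Let $G = \bigoplus_{k \in \Z} G_k$ be a finite-dimensional real vector space, and let $N: G_k \to G_{k-2}$ be an operator. We consider two types of Hodge data with centre $w \in \Z$:
\begin{itemize}
\item \emph{monodromy type}: $G_k$ is a Hodge structure of weight $w+k$ and $N$ has type $(-1,-1)$;
\item \emph{cohomological type}: $G_k$ is a Hodge structure of weight $w-k$ and $N$ has type $(1,1)$.
\end{itemize}
Let $S$ be a $(-1)^w$-symmetric form on $G$, given by morphisms $G_k \otimes G_{-k} \to \R(-w)$, for which $N$ is skew-adjoint.

\begin{definition} \label{lefschetz}
The triple $(G, N, S)$ is a Lefschetz structure if for every $k \geq 0$ the map $N^k: G_k \to G_{-k}$ is bijective and $S(\cdot, N^k \cdot)$ polarises the primitive part $G_k \cap \ker N^{k+1}$.
\end{definition}

These conditions are open among the pairs $(N, S)$ as above. A bigraded Lefschetz structure, with commuting operators $N_1, N_2$ of bidegrees $(-2,0)$ and $(0,-2)$, is defined in the same way. If both operators have the same type, then $N_1 + N_2$ defines a Lefschetz structure for the total grading. Indeed the positivity condition can be expressed with the Weyl element of $SL_2$ \cite[4.3]{GN90}, and the Weyl element of the diagonal in $SL_2 \times SL_2$ is the product of those of the factors.

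We follow the sign conventions of \cite{Sai88}. In particular a pairing induced on cohomology in degree $-j$ includes the factor $(-1)^{j(j-1)/2}$. We will use three results of linear algebra.

\begin{enumerate}[(L1)]
\item \cite[4.2.2]{Sai88}, \cite[4.5]{GN90} Let $G$ be a bigraded Lefschetz structure with one operator of each type. Let $d$ be a differential of bidegree $(-1,-1)$ which is a morphism of Hodge structures, commutes with both operators and is self-adjoint up to sign. Then $\ker d / \im d$ is a bigraded Lefschetz structure.

\item \cite[5.2.15]{Sai88} Let $G, G'$ be Lefschetz structures of monodromy type with centres $w-1$ and $w$. Let $c: G_k \to G'_{k-1}$ and $v: G'_k \to G_{k-1}(-1)$ be morphisms of Hodge structures such that $vc = N$ and $cv = N$. Suppose that $c$ and $v$ are adjoint, with the sign that holds for $\can$ and $\Var$ in (S3) below. Then $G' = \im c \oplus \ker v$.

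\item \cite[4.66]{CKS86}, \cite[6.16]{Sch73} Let $(V, W, F, S)$ be a real mixed Hodge structure with commuting skew-adjoint operators $N_0, N_1$ of type $(-1,-1)$. Suppose that it is polarised, with centre $w$, by $a_0N_0 + a_1N_1$ for all $a_0, a_1 > 0$. Then $\exp(z_0N_0 + z_1N_1)F$ is a nilpotent orbit. Hence for $u \gg 0$ the filtration $\exp(\sqrt{-1}\,uN_1)F$ and the monodromy filtration of $N_0$, centred at $w$, define a mixed Hodge structure polarised by $N_0$.
\end{enumerate}

\subsection{Hodge modules}

Pure Hodge modules are always polarisable, and mixed Hodge modules are graded-polarisable. They are defined over $\Q$; we denote the underlying real perverse sheaf by the same letter. We write $f_+$ for the direct image of the underlying filtered $\sD$-module, which is defined on singular spaces and is compatible with composition \cite[\S 2]{Sai88}, \cite[2.13]{Sai90a}. We need the following parts of Saito's theory.

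\begin{enumerate}[(S1)]
\item \cite[3.21]{Sai90a} A pure Hodge module is a locally finite direct sum of modules with irreducible strict support. Those with strict support $Z$ correspond to generically defined polarisable variations of Hodge structure on $Z$ with quasi-unipotent local monodromy. Polarisations correspond to polarisations, up to a sign depending on $\dim Z$.

\item \cite[5.3.1]{Sai88}, \cite[2.14]{Sai90a} Let $p$ be a projective morphism with relatively ample class $\ell$. For a mixed Hodge module $M$ the complex $p_+M$ is strict, the $\mathcal H^i p_+ M$ are mixed Hodge modules, and their formation commutes with nearby cycles. If $M$ is polarised of weight $w$, then $\mathcal H^i p_+M$ is pure of weight $w+i$, the class $\ell$ satisfies the relative hard Lefschetz theorem, and the induced pairings polarise the primitive parts. In particular $p_+M \simeq \bigoplus \mathcal H^i p_+M[-i]$, compatibly with the Hodge filtration and the rational structure.

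\item \cite[\S 5.2]{Sai88}, \cite[2.6, 2.17, 3.27]{Sai90a} For a holomorphic function $g$, the nearby cycles $\psi_g$, their unipotent part $\psi_{g,1}$ and the unipotent vanishing cycles $\phi_{g,1}$ are exact functors on mixed Hodge modules, compatible with duality. They carry a functorial nilpotent operator $N$. If $M$ is polarised of weight $w$, they are limit modules in the sense of Definition \ref{limit} below, with centres $w-1$, $w-1$ and $w$. The morphisms $\can: \psi_{g,1}M \to \phi_{g,1}M$ and $\Var: \phi_{g,1}M \to \psi_{g,1}M(-1)$ are adjoint up to a universal sign, and both compositions are equal to $N$.

\item \cite[3.3.17]{Sai88} Let $f: X \to Y$ be a proper map of manifolds, $g$ a holomorphic function on $Y$ and $M$ a mixed Hodge module on $X$. If $f_+ \psi_{g \circ f}M$ and $f_+ \phi_{g \circ f,1}M$ are strict, then $f_+M$ is strict in a neighbourhood of $g^{-1}(0)$.
\end{enumerate}

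Note that (S4) involves no positivity assumption on $f$.

\begin{definition} \label{limit}
A limit module with centre $w$ is a mixed Hodge module $\Psi$ with a self-duality $S: \Psi \simeq \mathbb D \Psi(-w)$ and a skew-adjoint morphism $N: \Psi \to \Psi(-1)$ such that for every $k \geq 0$ the map
$$
N^k: \Gr^W_{w+k} \Psi \longrightarrow \Gr^W_{w-k} \Psi(-k)
$$
is an isomorphism and $S(\cdot, N^k \cdot)$ polarises the primitive part of $\Gr^W_{w+k}\Psi$.
\end{definition}

The only analytic input is the following theorem. It was proved for $L^2$-cohomology in \cite{CKS87, KK87}. The comparison with the Hodge filtration of the $\sD$-module was announced in \cite{KK86}, and a complete proof is given in \cite{Moc22}.

\begin{theorem} \label{KK}
Let $Z$ be a connected compact K\"ahler manifold with a K\"ahler class $\eta$, and let $a$ be the map to a point. Let $(M,S)$ be a polarised Hodge module of weight $w$ with strict support $Z$, smooth outside a simple normal crossing divisor. Then $a_+M$ is strict, and $G_k = H^{-k}(Z, M)$, with $\eta$ and the induced pairing, is a Lefschetz structure of cohomological type with centre $w$.
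\end{theorem}

\begin{lemma} \label{classC}
Let $Z$ be a compact complex space in class $\sC$, and let $M$ be a mixed Hodge module on $Z$. Then $a_+M$ is strict, the groups $H^j(Z,M)$ carry functorial mixed Hodge structures, and the weight spectral sequence degenerates at $E_2$. If $M$ is pure of weight $w$, then $H^j(Z,M)$ is pure of weight $w+j$, and a K\"ahler class acts with type $(1,1)$.
\end{lemma}

\begin{proof}
Suppose first that $M$ is pure with strict support $Z$. There is a projective bimeromorphic morphism $\pi: \hat Z \to Z$ from a K\"ahler manifold. Indeed a projective resolution of $Z$ is dominated by a K\"ahler manifold, and a bimeromorphic morphism from a compact K\"ahler manifold onto a manifold is projective, since a K\"ahler class is the sum of a pull-back and an exceptional $\R$-divisor. Blowing up further, we can suppose that the module $\hat M$ with strict support $\hat Z$ which corresponds to $M$ satisfies the assumptions of Theorem \ref{KK}.

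By (S2), the module $M$ is a direct summand of $\pi_+ \hat M$. This gives strictness and purity. The pull-back of a K\"ahler class is a difference of K\"ahler classes on $\hat Z$, so it acts with type $(1,1)$. The mixed case follows from the pure case by Deligne's theorem on mixed Hodge complexes, cf. \cite[2.15]{Sai90a}.
\end{proof}

\section{Two lemmas on Lefschetz structures}

The first lemma is a rescaling argument of a kind familiar from \cite{CKS86, dCM05}.

\begin{lemma} \label{rescale}
Let $G$ and $S$ be as before Definition \ref{lefschetz}, and let $A, B$ be two skew-adjoint operators of degree $-2$ and of the given type. Let $L_\bullet$ be a finite increasing filtration of $G$ by graded Hodge substructures, and let $d \in \Z$. Suppose that
$$
A L_i \subset L_{i+d}, \qquad B L_i \subset L_i, \qquad S(L_i, L_j) = 0 \ \mbox{ if } i+j<0,
$$
and that $(\Gr^L G, \Gr A + \Gr B, \Gr S)$ is a Lefschetz structure. Then $(G, s^{-d}A + B, S)$ is a Lefschetz structure for all real $s \gg 0$.
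\end{lemma}

\begin{proof}
Choose a splitting $G = \bigoplus G^i$ of $L_\bullet$ by graded Hodge substructures, and let $T_s$ be the multiplication by $s^i$ on $G^i$. The automorphism $T_s$ transforms our triple into
$$
\big( G, \ T_s (s^{-d}A + B) T_s^{-1}, \ S(T_s^{-1} \cdot, T_s^{-1} \cdot) \big).
$$
Here the component $G^i \to G^{i+e}$ of $A$ is multiplied by $s^{e-d}$, where $e \leq d$, and that of $B$ by $s^e$, where $e \leq 0$. The restriction of $S$ to $G^i \otimes G^j$ is multiplied by $s^{-i-j}$, where $i+j \geq 0$. So for $s \to \infty$ the triple converges to $(\Gr^L G, \Gr A + \Gr B, \Gr S)$, and we conclude by openness.
\end{proof}

The second lemma extends (L2) to the case where $vc$ lies only on the boundary of the cone of polarising operators.

\begin{lemma} \label{splitting}
Let $V, V'$ be graded spaces of monodromy type with centres $w-1$ and $w$ and pairings $S, S'$. Let $N_0, N_1$ be commuting operators on both spaces such that $aN_0 + N_1$ defines Lefschetz structures for every real $a \geq 0$. Let
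$$
c: V_k \to V'_{k-1}, \qquad v: V'_k \to V_{k-1}(-1)
$$
be morphisms of Hodge structures which commute with $N_1$, are adjoint as in {\rm (L2)}, and satisfy $vc = N_0$ and $cv = N_0$. Then $V' = \im c \oplus \ker v$.
\end{lemma}

\begin{proof}
We view $V$ and $V'$ as split mixed Hodge structures, and let $L_\bullet$ be the monodromy filtration of $N_0$ centred at $0$. By (L3) there is a $u > 0$ such that $F_u = \exp(\sqrt{-1}\,uN_1)F$ and $L_\bullet$ define on both spaces mixed Hodge structures polarised by $N_0$. Thus $\Gr^L_k V$ has weight $w-1+k$ and $\Gr^L_k V'$ has weight $w+k$. We have $c F_u^p \subset F_u^p$ and $v F_u^p \subset F_u^{p-1}$. Since $c$ and $v$ commute with $N_0$, they preserve $L_\bullet$.

\emph{We claim that $c$ and $v$ map $L_k$ into $L_{k-1}$.} Granting this, $c: V \to V'$ and $v: V' \to V(-1)$ are morphisms for the new mixed Hodge structures. By (L2) we have $\Gr^L V' = \im \Gr c \oplus \ker \Gr v$. Since $\Gr^L$ is exact and faithful on mixed Hodge structures, the lemma follows.

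\emph{Proof of the claim.} Let $c_0$ and $v_0$ be the maps of degree $0$ induced on $\Gr^L$. They commute with $N_0$, so it suffices to show that they vanish on the primitive parts $P \subset \Gr^L_k V$ and $P' \subset \Gr^L_k V'$. Since $N_0 L_k \subset L_{k-2}$, we have $v_0c_0 = 0$ and $c_0v_0 = 0$.

The real map $c_0: P \to P'$ preserves the Hodge filtration and the weights differ by one, so $c_0 = \alpha + \beta$ with $\alpha$ of type $(1,0)$ and $\beta$ of type $(0,1)$. Up to sign $v_0$ is the adjoint of $c_0$ for the polarisations. These differ from the Hodge metrics by the Weil operator, so
$$
v_0 = \pm \sqrt{-1}\,(\alpha^* - \beta^*),
$$
where $*$ denotes the adjoint for the Hodge metrics. The component of type $(-1,1)$ of $v_0c_0 = 0$ gives $\alpha^* \beta = 0$. The component of type $(0,0)$ of $c_0v_0 = 0$ gives $\alpha \alpha^* = \beta \beta^*$. Hence $(\alpha\alpha^*)^2 = \alpha \alpha^* \beta \beta^* = 0$, which implies $\alpha = \beta = 0$.
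\end{proof}

\section{Hard Lefschetz on compact K\"ahler spaces}

\begin{definition}
Let $M$ be a pure Hodge module on a compact space $Z$ in class $\sC$. A class $\eta \in H^2(Z, \R)$ is a Lefschetz class for $M$ if, for every polarisation of $M$, it defines on $G_k = H^{-k}(Z,M)$ a Lefschetz structure of cohomological type.
\end{definition}

The summands of $M$ with different strict supports are orthogonal, so this property can be checked on each of them. The next statement is the core of the argument in \cite[\S 5.3]{Sai88} and \cite{GN90}.

\begin{proposition} \label{cohomology}
Let $(\Psi, N, S)$ be a limit module with centre $w$ on a compact space $Z$ in class $\sC$. Suppose that $\eta$ is a Lefschetz class for every $\Gr^W_k \Psi$. Then
$$
\bigoplus_{k,l} \Gr^W_{w+k-l} H^{-l}(Z, \Psi),
$$
with the operators $N$ and $\eta$ and the pairing induced by $S$, is a bigraded Lefschetz structure. In particular $\eta^l: H^{-l}(Z, \Psi) \to H^l(Z, \Psi)$ is bijective for $l \geq 0$.
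\end{proposition}

\begin{proof}
The $E_1$-term of the weight spectral sequence is
$$
G_{k,l} = H^{-l}(Z, \Gr^W_{w+k}\Psi).
$$
Applying the hypothesis to the $N$-primitive parts of $\Gr^W \Psi$, we see that it is a bigraded Lefschetz structure. The differential $d_1$ has bidegree $(-1,-1)$ and is a morphism of Hodge structures. It commutes with $N$ and $\eta$, since both act on the filtered perverse sheaf $(\Psi, W)$. It is self-adjoint up to sign, since $S$ is a duality of $(\Psi, W)$. We conclude with (L1) and the degeneration at $E_2$ from Lemma \ref{classC}.
\end{proof}

\begin{lemma} \label{projective}
Let $B$ be a compact K\"ahler space with a K\"ahler class $\eta$ which is a Lefschetz class for all pure Hodge modules on $B$. Let $p: E \to B$ be projective with relatively ample class $\ell$, and let $M$ be a pure Hodge module on $E$. Then $p^*\eta + \varepsilon \ell$ is a Lefschetz class for $M$ if $0 < \varepsilon \ll 1$.
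\end{lemma}

\begin{proof}
The classes $p^*\eta$ and $\ell$ are differences of K\"ahler classes, so they act with type $(1,1)$ on $G = H^*(E,M)$. Fix a polarisation of $M$, and let $L_i \subset G$ be the image of the cohomology of ${}^p\tau_{\leq i} Rp_*M$. By (S2) this is a filtration by Hodge substructures and
$$
\Gr^L_i H^{i+j}(E,M) = H^j(B, \mathcal H^i p_+M).
$$
We have $\ell L_i \subset L_{i+2}$ and $(p^*\eta) L_i \subset L_i$, and $L_i$ is orthogonal to $L_{i'}$ if $i+i'<0$. By (S2) and the hypothesis on $\eta$, the operators $\ell$ and $\eta$ make $\Gr^L G$ a bigraded Lefschetz structure. So Lemma \ref{rescale} applies with $A = \ell$, $B = p^*\eta$ and $d=2$.

The bound on $\varepsilon$ does not depend on the polarisation. Indeed the polarisations span a convex cone of non-degenerate real pairings, so once the Lefschetz isomorphisms hold, the signatures on the primitive parts are constant on this cone.
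\end{proof}

Theorem \ref{absolute} is the case $M = \IC_Z$ of the following statement.

\begin{theorem} \label{coefficients}
Let $Z$ be a compact complex space, and let $\eta \in H^2(Z,\R)$ be a class whose restriction to every irreducible component is a K\"ahler class. Then $\eta$ is a Lefschetz class for every pure Hodge module $M$ on $Z$.
\end{theorem}

\begin{proof}
We can suppose that $Z$ is irreducible and is the strict support of $M$. We argue by induction on $\dim Z$, the case of a point being trivial.

\emph{Step 1. Reduction to one blow-up.} After finitely many blow-ups with nowhere dense centres, $Z$ and the strict transform of $M$ satisfy the assumptions of Theorem \ref{KK}. So by a second induction it suffices to treat the following situation. The morphism $Z' \to Z$ is the blow-up of an ideal $\mathcal I$ with zero set $B \subsetneq Z$, and every K\"ahler class on $Z'$ is a Lefschetz class for the module $M'$ with strict support $Z'$ that corresponds to $M$.

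\emph{Step 2. Degeneration to the normal cone.} Let $t$ be the coordinate on $\C$, and let
$$
\rho: \mathcal Z \longrightarrow Z \times \C
$$
be the blow-up of $\mathcal I + (t)$. Set $\ell = c_1(\sO_{\mathcal Z}(1))$. The fibre $\mathcal Z_0$ over $t=0$ is the union of $Z'$ and $E = \rho^{-1}(B \times \{0\})$. Fix a polarisation $S$ of $M$. Let $\tilde M$ be the polarised Hodge module with strict support $\mathcal Z$ which extends the pull-back of $(M,S)$ to $Z \times \C^*$. By (S3), $\Psi = \psi_t \tilde M$ is a limit module on $\mathcal Z_0$.

The module $\Gr^W \Psi$ has finitely many summands with strict support. Since $\Psi$ coincides with $M$ on $Z \setminus B$, one of them is $M'$ and all the others are supported on $E$. Set $\eta_\varepsilon = \rho^*\eta + \varepsilon \ell$ with $0 < \varepsilon \ll 1$. This class is K\"ahler on $Z'$, so it is a Lefschetz class for $M'$. Since $\dim B < \dim Z$, it is a Lefschetz class for the other summands by Lemma \ref{projective}. Thus Proposition \ref{cohomology} applies to $\Psi$ and $\eta_\varepsilon$.

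\emph{Step 3. Conclusion.} The morphism $\rho$ is an isomorphism over $t \neq 0$. So $\rho_+ \tilde M$ is the direct sum of the pull-back of $M$ and a complex supported on $t=0$, and the latter has no nearby cycles. By (S2) we obtain $\rho_+ \Psi \simeq M$, hence isomorphisms
$$
H^j(\mathcal Z_0, \Psi) \simeq H^j(Z, M)
$$
which respect the Hodge filtrations and the pairings. The family is constant over $\C^*$, so $N$ acts by zero. The line bundle $\sO_{\mathcal Z}(1)$ is trivial over $\C^*$, so $\ell$ acts by zero on the nearby cycles, and $\eta_\varepsilon$ acts as $\eta$. Therefore the bigraded structure of Proposition \ref{cohomology} is concentrated in $k=0$, where it is $(H^*(Z,M), \eta, S)$.
\end{proof}

\section{Iterated nearby cycles}

\begin{proposition} \label{iteration}
Let $X$ be a complex space, and let $\mathcal F$ be a finite set of polarised Hodge modules on $X$. Let $g_1, \ldots, g_m$ be holomorphic functions whose common zero set meets the support of each $M \in \mathcal F$ in a compact set. Then there are rational numbers $a_1, \ldots, a_m > 0$ with the following property.

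For every $M \in \mathcal F$, every choice of functors $\Phi_j \in \{\psi_{g_j}, \psi_{g_j,1}, \phi_{g_j,1}\}$ with operators $N_j$, and every rational $a \geq a_1$, the mixed Hodge module
$$
\Psi = \Phi_m \cdots \Phi_1 M,
$$
with the induced pairing and the operator $aN_1 + a_2N_2 + \ldots + a_mN_m$, is a limit module. Its centre is the weight of $M$ minus the number of $j$ such that $\Phi_j \neq \phi_{g_j,1}$.
\end{proposition}

\begin{proof}
We argue by induction on $m$, the case $m=0$ being trivial. Replacing $X$ by a relatively compact open subset, we can suppose that all the filtrations are finite. By (S3), $\Phi_1M$ is a limit module; denote its centre by $w_1$. The primitive parts of $\Gr^W \Phi_1 M$, for all $M$ and $\Phi_1$, form a finite set of polarised Hodge modules supported on $g_1 = 0$. Let $a_2, \ldots, a_m$ be given by the induction hypothesis for this set, and put
$$
\Phi' = \Phi_m \cdots \Phi_2, \qquad N' = a_2N_2 + \ldots + a_mN_m.
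$$
The functor $\Phi'$ is exact, so $L_i = \Phi'(W_{w_1+i} \Phi_1M)$ is a filtration of $\Psi$ by mixed Hodge submodules. By functoriality $N_1L_i \subset L_{i-2}$ and $N'L_i \subset L_i$, and $L_i$ is orthogonal to $L_j$ if $i+j<0$. Moreover
$$
\Gr^L \Gr^W \Psi = \Gr^W \Phi'(\Gr^W \Phi_1M).
$$
Decompose $\Gr^W \Phi_1M$ into its primitive parts and their images under the powers of $N_1$. By the induction hypothesis the right hand side is then a bigraded Lefschetz object for $N_1$ and $N'$, whose biprimitive parts are polarised.

The module $\Gr^W \Psi$ has compact support, so it has finitely many summands with strict support. Choose a general point on each support and take the fibre of the corresponding variation. By (S1) the conditions of Definition \ref{limit} can be checked on these fibres. Lemma \ref{rescale} applies to each of them with $A = N_1$, $B = N'$ and $d=-2$. Thus $aN_1 + N'$ has the required properties for all $a \gg 0$.
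\end{proof}

Let now $Y \subset \C^m$ be a polydisc around $0$ with coordinates $t_1, \ldots, t_m$. We consider the functor on constructible complexes
$$
\Xi = (\psi_{t_m} \oplus \phi_{t_m,1}) \circ \cdots \circ (\psi_{t_1} \oplus \phi_{t_1,1}).
$$
It is exact for the perverse $t$-structure and its values are supported at $0$. So it sends a perverse sheaf to a vector space.

\begin{lemma} \label{conservative}
Let $P$ be a perverse sheaf on $Y$ such that $\Xi P = 0$. Then $P$ vanishes near $0$. Hence a morphism $u$ of perverse sheaves is an isomorphism near $0$ if $\Xi u$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $t$ be a coordinate. By induction it is enough to show that if $0$ lies in the closed support of $P$, then it lies in that of $\psi_t P \oplus \phi_{t,1}P$. If $P$ is supported on $t=0$ near $0$, then $\phi_{t,1}P = P$. Otherwise $P$ has a subquotient $\IC_Z(L)$ with $L \neq 0$, where $Z$ is irreducible, contains $0$ and is not contained in $t=0$. At a general point of any component of $Z \cap \{t=0\}$ the Milnor fibre of $t|_Z$ is a non-empty disjoint union of contractible sets, on which $L$ is defined. So $\psi_t \IC_Z(L)$ is non-zero at these points, and $0$ lies in their closure. We conclude by exactness of $\psi_t$. For the second statement apply the first one to the kernel and cokernel of $u$.
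\end{proof}

\section{The decomposition theorem -- Proof of Theorem \ref{main}}

If $f: X \to Y$ is proper, then $H^2(X_y,\R)$ is the direct limit of the groups $H^2(f^{-1}(U), \R)$, where $U$ runs over the neighbourhoods of $y$. So a class on $X_y$ extends after shrinking $Y$. The complex $\IC_X$ underlies a direct sum of pure Hodge modules, hence Theorem \ref{main} is a special case of the following result.

\begin{theorem} \label{general}
Let $f: X \to Y$ be a proper holomorphic map, and let $y \in Y$. Let $\eta \in H^2(X, \R)$ be a class whose restriction to every irreducible component of $X_y$ is a K\"ahler class. Let $M$ be a pure Hodge module on $X$, and set $P^i = \pH^i(Rf_*M)$. Then in a neighbourhood of $y$ the following holds.
\begin{enumerate}[a)]
\item The morphisms $\eta^i: P^{-i} \to P^i$ are isomorphisms, and $Rf_*M \simeq \bigoplus P^i[-i]$.
\item Every $P^i$ is a direct sum of intersection complexes of local systems.
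\end{enumerate}
\end{theorem}

\begin{proof}
Composing $f$ with a local embedding, we can suppose that $Y$ is a polydisc and $y=0$. Fix a polarisation of $M$. We denote by $\Xi$ also the functor on $X$ defined by the functions $t_j \circ f$. It is a direct sum of $2^m$ functors $\Xi_\sigma = \Phi_m \cdots \Phi_1$, and its values are supported on the compact space $X_y$. Nearby and vanishing cycles commute with proper direct images and with the cup product by $\eta$. So for every perverse sheaf $K$ on $X$ we have
\begin{equation} \label{basechange}
\Xi \, \pH^i(Rf_*K) = \bigoplus_\sigma H^i(X_y, \Xi_\sigma K).
\end{equation}

\emph{Step 1. The Lefschetz isomorphisms.} By Proposition \ref{iteration} every $\Xi_\sigma M$ is a limit module. By Theorem \ref{coefficients} and Proposition \ref{cohomology} the map
$$
\eta^i: H^{-i}(X_y, \Xi_\sigma M) \longrightarrow H^i(X_y, \Xi_\sigma M)
$$
is bijective. Thus $\eta^i: P^{-i} \to P^i$ is an isomorphism near $0$ by \eqref{basechange} and Lemma \ref{conservative}. The splitting of $Rf_*M$ follows from Deligne's criterion \cite{Del68}. This proves a).

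\emph{Step 2. For every germ $h \in \sO_{Y,0}$ we have, near $0$,}
\begin{equation} \label{canvar}
\phi_{h,1}P^i = \im(\can) \oplus \ker(\Var).
\end{equation}
Shrink $Y$ so that $h$ is defined, and set $g = h \circ f$. Fix $\sigma$ and put
$$
H^i = H^i(X_y, \Xi_\sigma \psi_{g,1}M), \qquad H'^i = H^i(X_y, \Xi_\sigma \phi_{g,1}M).
$$
The maps $\can$ and $\Var$ induce morphisms of mixed Hodge structures $c: H^i \to H'^i$ and $v: H'^i \to H^i(-1)$. By \eqref{basechange} and Lemma \ref{conservative} it suffices to show that $H'^i = \im c \oplus \ker v$, and this can be checked on $\Gr^W$.

We apply Proposition \ref{iteration} to the functions $g, t_1 \circ f, \ldots, t_m \circ f$, in this order. Let $N_0$ be the operator attached to $g$. We obtain a combination $N'$ of the other operators such that, for all large rational $a$, the operator $aN_0 + N'$ makes both $\Xi_\sigma \psi_{g,1}M$ and $\Xi_\sigma \phi_{g,1}M$ limit modules. The second centre exceeds the first by one. By Theorem \ref{coefficients} and Proposition \ref{cohomology}, the spaces $\Gr^W H^*$ and $\Gr^W H'^*$ are bigraded Lefschetz structures for $aN_0+N'$ and $\eta$.

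The Lefschetz isomorphisms fail for at most finitely many real values of $a$, and the signatures are locally constant elsewhere. So the same conclusion holds for all real $a \geq a_0$, with $a_0$ large. Set $N_1 = a_0N_0 + N'$.

Since $c$ and $v$ commute with $\eta$, it is enough to consider the $\eta$-primitive parts $V \subset \Gr^W H^{-l}$ and $V' \subset \Gr^W H'^{-l}$ for $l \geq 0$. By functoriality $c$ and $v$ commute with $N_1$, and both compositions are equal to $N_0$. The pairings on $V$ and $V'$ are obtained from those on $\psi_{g,1}M$ and $\phi_{g,1}M$ by the same operations, so $c$ and $v$ are adjoint with the same sign as $\can$ and $\Var$. Thus Lemma \ref{splitting} applies and proves \eqref{canvar}.

\emph{Step 3. Conclusion.} Let $P$ be a perverse sheaf near $0$ which satisfies \eqref{canvar} for every germ $h$. We show by induction on the dimension of its support $Z$ that $P$ is a direct sum of intersection complexes near $0$. This is clear if $\dim Z = 0$.

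Otherwise choose $h$ which vanishes identically on no component of the germ $(Z,0)$, and such that outside $h=0$ the space $Z$ is smooth and $P$ is a shifted local system on each component. By \cite[5.1.4]{Sai88} the equality \eqref{canvar} means that $P = P' \oplus P''$, where $P''$ is supported on $h=0$ and $P'$ has no non-zero subobject or quotient supported on $h=0$. So $P'$ is the intermediate extension of its restriction to $h \neq 0$, i.e. a direct sum of intersection complexes. The summand $P''$ satisfies \eqref{canvar} for every germ, and its support has smaller dimension. This proves b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cycles}]
Set $m = \dim Y$ and $L = R^kf_*\R|_{Y^\circ}$. By Theorem \ref{main} the complex $\IC_Y(L)[-m-k]$ is a direct summand of $Rf_*\R$ near $y$, and it accounts for all of $R^kf_*\R$ over $Y^\circ$. Its stalk at $y$ in degree $k$ is $H^0(B \cap Y^\circ, L)$, which is the space of invariant classes.
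\end{proof}

\begin{proof}[Proof of Corollary \ref{nearby}]
We show by induction on $\dim T$ that the statement holds for the fibres over any irreducible germ $(T,y) \subset (Y,y)$. Let $f_T: X_T \to T$ be the reduced base change. By the stratification theorem for proper maps there is a nowhere dense analytic subset $T' \subset T$ such that $T \setminus T'$ is smooth and $f_T$ is a topologically locally trivial stratified map over it. For $y' \in T \setminus T'$ the stalk of $\pH^i(Rf_{T*}\IC_{X_T})$ at $y'$ is then $H^i(X_{y'}, \IC_{X_{y'}})$, placed in degree $-\dim T$. So Theorem \ref{main}, applied to $f_T$, gives the statement for $y' \in T \setminus T'$ close to $y$. The induction hypothesis applies to the finitely many components of $(T',y)$.
\end{proof}

\begin{remark} \label{hopf}
It is not enough that $X_y$ is Moishezon. Kodaira \cite{Kod68} constructed a degeneration of Hopf surfaces, with smooth total space, whose central fibre $X_0$ is the Hirzebruch surface $\mathbb F_1$ with two disjoint sections identified. These sections have different classes, so $H^3(X_0,\R) = 0$ by the Mayer--Vietoris sequence. On the other hand $H^3(X_t, \R) = \R$ is invariant under monodromy. Thus Corollary \ref{cycles} fails.
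\end{remark}

\section{Strictness and injectivity -- Proof of Theorem \ref{injectivity}}

\begin{proposition} \label{strict}
Let $f: X \to Y$ be a proper map of complex manifolds, and let $y \in Y$ be a point such that $X_y$ is in class $\sC$. Then $f_+M$ is strict near $y$ for every mixed Hodge module $M$ on $X$.
\end{proposition}

\begin{proof}
Let $t_1, \ldots, t_m$ be coordinates centred at $y$, and set $g_j = t_j \circ f$. We prove the statement for the modules supported on $g_1 = \ldots = g_k = 0$ by descending induction on $k$. If $k=m$, then $M$ is a mixed Hodge module on $X_y$, and $f_+M$ is the direct image of $a_+M$ under the inclusion of $y$. It is strict by Lemma \ref{classC}.

If $k<m$, the induction hypothesis applies to the mixed Hodge modules $\psi_{g_{k+1}}M$ and $\phi_{g_{k+1},1}M$. After shrinking $Y$ their direct images are strict, and we conclude with (S4).
\end{proof}

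The passage from strictness to injectivity is the argument of \cite{EV92}, in the language of Hodge modules.

\begin{proof}[Proof of Theorem \ref{injectivity}]
We can suppose that $Y$ is a polydisc. Let $B$ be the reduced divisor $\supp \Delta$, and set $\mathcal L = L \otimes \omega_X(B)^{-1}$. For some $r > 0$ we have
$$
\mathcal L^{\otimes r} \simeq \sO_X(-r(B - \Delta)).
$$
So $\mathcal L$ carries a flat logarithmic connection with finite monodromy, whose residues are the coefficients of $B - \Delta$ and lie in $[0,1)$. Its local system is a direct summand of $\mathbb V \otimes \C$, where $\mathbb V$ is the direct image of $\Q$ under a cyclic \'etale cover of $X \setminus B$. Hence $\mathcal L$ is a direct summand of the Deligne extension $\mathcal V$ of $\mathbb V$ with residues in $[0,1)$.

We view $\mathbb V$ as a variation of type $(0,0)$, and let $M$ be the mixed Hodge module $j_*\mathbb V[\dim X]$, where $j$ is the inclusion of $X \setminus B$. Its right $\sD$-module is $\sM = \omega_X \otimes \mathcal V(*B)$, and the first non-zero step of the Hodge filtration is $F_p\sM = \omega_X(B) \otimes \mathcal V$ \cite[3.10, 3.11]{Sai90a}. Thus $L$ is a direct summand of $F_p \sM$. Since $F_p f_+\sM = Rf_*F_p\sM$, Proposition \ref{strict} shows that
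$$
R^if_*L \longrightarrow \mathcal H^i f_+ \sM
$$
is injective near $y$. This map factors through $R^if_*\sM$. Since $L \subset L(D) \subset \sM$, it also factors through $R^if_*L(D)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{torsionfree}]
Let $h \in \sO_{Y,y}$ be a non-zero divisor. After shrinking $Y$, the function $h \circ f$ is defined on $X$ and vanishes on no open subset. Let $\pi: \hat X \to X$ be a projective log resolution of $(X, \Delta)$ and $h \circ f$, and let $H$ be the divisor of $h \circ f \circ \pi$. The fibre of $f \circ \pi$ over $y$ is in class $\sC$.

Since $(X,\Delta)$ is klt, there is an effective exceptional divisor $E$ such that
$$
\hat L := \pi^*L(E) \sim_\Q K_{\hat X} + \hat\Delta,
$$
where $\hat \Delta$ has coefficients in $[0,1)$. We have $R\pi_*\hat L = L$ by the relative Kawamata--Viehweg vanishing theorem \cite{Nak87}. As $H$ is principal, we also have $\hat L \sim_\Q K_{\hat X} + \hat\Delta + \varepsilon H$ for a small rational $\varepsilon > 0$. By Theorem \ref{injectivity}, applied with $D = H$, the multiplication by $h$ is injective on $(R^if_*L)_y$.

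So the torsion subsheaf of $R^if_*L$ vanishes at $y$, hence near $y$ by coherence. For $i > \dim X - \dim Y$ the sheaf $R^if_*L$ is zero at the general point of $Y$, which gives the last statement.
\end{proof}

\begin{remark} \label{nakamura}
Some hypothesis on the fibre is necessary. Nakamura \cite{Nak75} constructed a smooth family of compact threefolds over a disc such that $h^0(X_t, K_{X_t})$ jumps at $t=0$. For this family $R^1f_*\omega_X$ has torsion.
\end{remark}

\end{document}
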